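\documentclass[10pt,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\J}{\mathcal J}
\newcommand{\G}{\mathcal G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\vt}{\vartheta}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\cl}{\chi_\lambda}
\newcommand{\ct}{\chi_\tau}

\title[Dimensions of Weierstrass-type graphs]{Assouad and Hausdorff dimensions of graphs of Weierstrass-type functions}
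\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let
\[
W(x)=\sum_{n\ge0}\lambda(x)\cdots\lambda(\tau^{n-1}x)\,g(\tau^nx).
\]
For analytic data on the circle we prove that either $W$ is Lipschitz, or the Hausdorff, box and Assouad dimensions of its graph all equal the root $s_1$ of a Bowen equation, and every level set has dimension at most $s_1-1$. In particular, the graph of the classical Weierstrass function with integer base $\ell$ has Assouad dimension $2+\log\lambda/\log\ell$, also after arbitrary phases are inserted. This answers a question of Fraser. The Hausdorff dimension formula needs only $C^1$ functions $\lambda$ and $g$. We also show that the classical function has an occupation density in every $L^q$, $q<\infty$.
\end{abstract}
\maketitle

\section{Introduction}

Identify $\T=\R/\Z$ with $[0,1)$. Fix closed intervals $I_i\subseteq[0,1]$ with disjoint interiors, indexed from left to right by $\Sigma=\{0,\dots,\ell-1\}$, $\ell\ge2$. Let $\tau$ be a cookie cutter: it maps each $I_i$ onto $[0,1]$ by a $C^{1+\alpha}$ diffeomorphism and sends all other points to $0$. Its repeller is denoted by $\J$. For a sequence of phases $\vt=(\vt_n)$ in $\T$, put
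\[
W_\vt(x)=\sum_{n\ge0}\lambda^n(x)\,g(\tau^nx+\vt_n),\qquad \lambda^n(x)=\lambda(x)\cdots\lambda(\tau^{n-1}x),
\]
and $W=W_0$. Here $\lambda:\T\to(0,1)$ and $g:\T\to\R$ are continuous, and $C^1$ on each $I_i$. When non-zero phases are used, we require $g\in C^1(\T)$. Throughout,
\begin{equation}\label{eq:ph}
\min_i\min_{I_i}\lambda|\tau'|>1 .
\end{equation}
We write $\G\phi$ for the graph of a function $\phi$.

Extend $\vt$ by zeros to negative indices, and let $\Theta(\vt)\subseteq\T^\Z$ be the set of limit points of its shifts $\sigma^n\vt$ as $n\to+\infty$. We call $W_\vt$ \emph{strongly non-degenerate} if no $W_{\vt'}$ with $\vt'\in\Theta(\vt)$ is Lipschitz. For $\vt=0$ this just says that $W$ is not Lipschitz.

Our first subject is the Hausdorff dimension of the graph. The box dimension for $\J=\T$ goes back to Bedford \cite{Bed}. Following \cite{Hunt,MW}, Otani \cite{Ota} bounded $\dim_H\G W_{|\J}$ above by the smaller of two roots of Bowen equations. He showed that the bound is attained for random phases under a hypothesis on the critical points of $g$, and asked whether it is attained for $W$ itself. For $\tau(x)=\ell x$ and constant $\lambda$, the answer is positive by Shen \cite{Shen} for the cosine (after \cite{Led,BBR}), by Ren and Shen \cite{RS} for analytic $g$, and by Li, Pan, Tong and Xu \cite{LPTX} for $g\in C^r$, $r>1$. The last paper treats, more generally, $C^{1+\alpha}$ surface repellers with a dominated splitting whose strong unstable direction depends on the past, and Bernoulli measures on such horseshoes. Non-integer bases, which we do not consider, are treated by Liu \cite{Liu} and, as reported there, by Iuzhakov \cite{Iuz} for the cosine with arbitrary phases.

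Our second subject is the Assouad dimension $\dim_A$. This is the infimum of those $s$ for which the part of the set in any ball of radius $R$ can be covered by $C(R/r)^s$ balls of radius $r<R$. It is governed by the worst points of the graph, which the results above do not see. Fraser \cite[Question 17.11.1]{Fra} asked for its value for the Weierstrass and Takagi graphs. For some Takagi functions it exceeds the box dimension \cite{Yu}, and in base $2$ it is one plus the largest dimension of a slice \cite{ABK}. For the classical Weierstrass function, Chrontsios-Garitsis \cite{CG} recently gave an upper bound below $2$. We find the exact value by proving a dimension formula for \emph{all} ergodic measures, and then passing to all slices by a variational argument.

We project along the strong leaves of Ledrappier \cite{Led} and use entropy growth, as in \cite{Hoc,BHR,RS}. The comparison of two projections is also the basis of \cite{Wu,LPTX}. The additional difficulty here is that a general ergodic measure has no product structure. We replace it by the fact that $n$ past digits carry only $o(n)$ information about the future. In place of an inverse theorem for sumsets we use a translation invariance argument, in the spirit of \cite{BQ}, which tolerates errors of this size.

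\section{Main results}

As in \cite{Ota}, define $s_1$ and $s_2$ through the topological pressure on $\J$ by
\begin{equation}\label{eq:bowen}
P_\J\big((1-s_1)\log|\tau'|+\log\lambda\big)=0,\qquad P_\J(s_2\log\lambda)=0 .
\end{equation}
If $\J=\T$, then $1<s_1\le s_2$. For an ergodic measure $\nu$ on $\J$ with entropy $h(\nu)$, let $\cl=-\int\log\lambda\,d\nu$, $\ct=\int\log|\tau'|\,d\nu$ and
\[
D(\nu)=\min\Big\{\frac{h(\nu)}{\cl},\ 1+\frac{h(\nu)-\cl}{\ct}\Big\}.
\]
The \emph{lift} of $\nu$ is its image under $x\mapsto(x,W_\vt(x))$.

\begin{theorem}\label{thm:an}
Let $\J=\T$ and $\tau'>0$, and let $\tau,\lambda,g$ be real analytic on the circle. If $W_\vt$ is strongly non-degenerate, then:
\begin{enumerate}
\item[(i)] $\dim_H\G W_\vt=\dim_B\G W_\vt=\dim_A\G W_\vt=s_1$;
\item[(ii)] $\dim_A\{x:W_\vt(x)=\phi(x)\}\le s_1-1$ for every Lipschitz function $\phi:[0,1]\to\R$;
\item[(iii)] the lift of every ergodic measure $\nu$ is exact dimensional, of dimension $D(\nu)$.
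\end{enumerate}
\end{theorem}

Call $\beta\in(0,1)$ \emph{exponentially separated} if, for some $c>0$ and infinitely many $n$, the $2^n$ sums $\sum_{k<n}\pm\beta^k$ are at mutual distance at least $c^n$. In $(1/2,1)$ this holds for all rationals, and outside a set of Hausdorff dimension zero \cite{Hoc}.

\begin{corollary}\label{cor}
Statements {\rm(i)--(iii)} hold, with $s_1=2+\log\lambda/\log\ell$, for
\[
\sum_{n\ge0}\lambda^n\cos\big(2\pi(\ell^nx+\vt_n)\big),
\]
for every integer $\ell\ge2$, every $\lambda\in(1/\ell,1)$ and every $\vt$. They also hold, with $\ell=2$, for the Takagi function $\sum_n\lambda^n\operatorname{dist}(2^nx,\Z)$ if $\lambda\in(1/2,1)$ and $1/(2\lambda)$ is exponentially separated.
\end{corollary}

Analyticity is not needed for the Hausdorff dimension. An \emph{invariant line field} is a pair of continuous functions $A,B:\J\to\R$ which satisfy, on every branch,
\[
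\tau'\cdot A\circ\tau=A-\lambda'/\lambda,\qquad \lambda\tau'\cdot B\circ\tau=B+Ag-g' .
\]

\begin{theorem}\label{thm:C1}
Assume one of the following.
\begin{enumerate}
\item[(a)] $\J=\T$, $\tau'>0$, and $W_\vt$ is strongly non-degenerate.
\item[(b)] $\vt=0$, $W_{|\J}$ is not Lipschitz, and there is no invariant line field.
\item[(c)] The $\vt_n$ are independent and uniformly distributed, $g\in C^1(\T)$ is not constant, and either $\J=\T$ or $\lambda$ is constant.
\end{enumerate}
Then, almost surely in case {\rm(c)},
\[
\dim_H\G W_{\vt|\J}=\dim_B\G W_{\vt|\J}=\min\{s_1,s_2\},
\]
and the lift of any given Gibbs measure $\nu$ is exact dimensional, of dimension $D(\nu)$.
\end{theorem}

Case (a) answers Otani's question for $\J=\T$ and $\tau'>0$, with no further hypothesis. Case (b) is close to \cite{LPTX}. It adds $C^1$ data, and systems whose strong directions are independent of the past on the graph but not off it.

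\begin{theorem}\label{thm:occ}
Let $\tau(x)=\ell x$, let $\lambda$ be constant and $g$ analytic on the circle, and suppose that $W$ is not Lipschitz. Then the image of Lebesgue measure under $W$ has a density in $L^q$ for every $q<\infty$. Moreover, $\G W$ has positive Hausdorff measure for the gauge $r^{s_1}(\log\frac1r)^\eps$, for every $\eps>0$.
\end{theorem}

The $s_1$-dimensional Hausdorff measure of the graph is finite by Lemma \ref{lem:cover} below. We have not been able to decide whether it is positive, or whether $q=\infty$ is allowed.

\begin{remark}\label{rem:ex}
The hypotheses cannot simply be dropped.

(1) \emph{Orientation.} Take four affine branches with slopes $4,-4,4,4$, and $\lambda=1/2$, so that $s_1=3/2$. Let $U$ be the continuous function on $[0,1]$ with $U=\frac12U\circ\tau$ on $I_0,I_1,I_2$ and $U=\frac12(1+U\circ\tau)$ on $I_3$. Then $W(x)=U(x)-x$ is continuous on $\T$, and $g=W-\frac12W\circ\tau$ is affine on each $I_i$. The graph of $U$ is a carpet on the $4\times2$ grid with three rectangles in one row and one in the other. McMullen's argument \cite{McM} is unaffected by the horizontal reflection of a rectangle and gives $\dim_H\G W=\log_2(1+\sqrt3)<3/2$. So Otani's question has a negative answer in its full generality, even for $\J=\T$.

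(2) \emph{Cantor repellers.} Take three separated affine branches of slope $9$, $\lambda=1/4$, and a smooth $g$ equal to $0,0,1$ on $I_0,I_1,I_2$. If $9^{-m}\asymp4^{-n}$, then $O(3^m2^{n-m})$ balls of radius $4^{-n}$ cover $\G W_{|\J}$. Its upper box dimension is therefore below $0.69$, whereas $s_2\approx0.79$, $s_1\approx0.87$, and $W_{|\J}$ is not Lipschitz. This also shows that the equality $\dim_B\G W_{|\J}=s_1$ in \cite[Theorem 1]{Ota} can fail when $\J\ne\T$.

(3) \emph{Analyticity.} Let $\tau(x)=3x$ and $\lambda=1/2$. Let $g\in C^\infty(\T)$ vanish on $[0,2/3]$ and be positive on $(2/3,1)$. Then $W(0)=0$ and $W(3^{-n}x)\ge2^{-n}g(x)$, so $W$ is not Lipschitz. But $W$ vanishes on a Cantor set of dimension $\log2/\log3>s_1-1$, so Theorem \ref{thm:an} fails for $C^\infty$ data.
\end{remark}

\section{Preliminaries}

Logarithms are to base $2$. We use the following notation.
\begin{itemize}
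\item $\rho_i:[0,1]\to I_i$ is the inverse branch. For a word $u=i_0\dots i_{n-1}$, let $\rho_u=\rho_{i_0}\circ\dots\circ\rho_{i_{n-1}}$, $I_u=\rho_u[0,1]$ and $\lambda_u=\max_{I_u}\lambda^n$. At endpoints, $\tau$ and all derivatives refer to the branch in use.
\item By bounded distortion and \eqref{eq:ph}, $\lambda^n\asymp\lambda_u$ on $I_u$, $\lambda_{uv}\asymp\lambda_u\lambda_v$, $|I_{uv}|\asymp|I_u||I_v|$, and $|I_u|\le C\kappa_0^n\lambda_u$ for some $\kappa_0<1$.
\item $\cU_r$ is the set of minimal words $u$ with $|I_u|\le r$.
\item $\Omega=\Sigma^\Z\times\T^\Z$ carries the shift $\sigma$. When only zero phases occur, the second factor is replaced by $\{0\}$. A point $\om$ has digits $i_n$ and phases $\vt_n$. Its \emph{past} is $(i_n)_{n<0}$, its \emph{future} is $(i_n)_{n\ge0}$, and $u_n=i_0\dots i_{n-1}$.
\item $x=x(\om)$ is the point of $\bigcap_nI_{u_n}$, and $y=y(\om)=W_\vt(x)$. Invariant measures on $\J$ are regarded as measures on $\Sigma^\Z$.
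\end{itemize}

\subsection*{Leaves and projections}
For $t=t_0\in[0,1]$, put $t_n=\rho_{i_{-n}}(t_{n-1})$ and
\begin{equation}\label{eq:AB}
A_\om(t)=-\sum_{n\ge1}\frac{(\lambda'/\lambda)(t_n)}{\tau'(t_1)\cdots\tau'(t_n)},\quad
B_\om(t)=\sum_{n\ge1}\frac{A_{\sigma^{-n}\om}(t_n)\,g(t_n+\vt_{-n})-g'(t_n+\vt_{-n})}{(\lambda\tau')(t_1)\cdots(\lambda\tau')(t_n)} .
\end{equation}
By \eqref{eq:ph} these functions are continuous in $(\om,t)$. They do not depend on the future, and their dependence on remote past digits is exponentially small. On $I_{i_0}$ they satisfy
\begin{equation}\label{eq:rec}
\tau'\cdot A_{\sigma\om}\circ\tau=A_\om-\lambda'/\lambda,\qquad
\lambda\tau'\cdot B_{\sigma\om}\circ\tau=B_\om+A_\om\, g(\cdot+\vt_0)-g'(\cdot+\vt_0).
\end{equation}
An \emph{$\om$-leaf} is a solution of $dV/dt=A_\om V+B_\om$. Let $\pi_\om(t,z)$ be the value at $0$ of the $\om$-leaf through $(t,z)$. This function is affine in $z$, with slope $\exp(-\int_0^tA_\om)$, and it is Lipschitz on bounded sets, uniformly in $\om$.

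The map $F_\om(t,z)=(\rho_{i_0}t,\ \lambda(\rho_{i_0}t)z+g(\rho_{i_0}t+\vt_0))$ sends $\G W_{\sigma\vt}$ into $\G W_\vt$. By \eqref{eq:rec}, it sends $\sigma\om$-leaves into $\om$-leaves. Put $F_\om^n=F_\om\circ\dots\circ F_{\sigma^{n-1}\om}$ and $X(\om)=\pi_\om(x,y)$. Then
\begin{equation}\label{eq:coc}
\pi_\om\circ F^n_\om=c_n+\Lambda_n\,\pi_{\sigma^n\om},\qquad X=c_n+\Lambda_n\,X\circ\sigma^n,
\end{equation}
where $c_n$ and $\Lambda_n\asymp\lambda_{u_n}$ depend only on the phases and on $(i_k)_{k<n}$. In particular, the graph over $I_u$ has diameter $O(\lambda_u)$.

\subsection*{Entropy along the leaves}
Let $\PP$ be an invariant probability measure on $\Omega$. \emph{All entropies $H$, mutual informations $I$ and conditional laws are also conditioned on the entire phase sequence}, and we omit this from the notation. Let $\cP$ and $\cF$ be the $\sigma$-algebras of the past and of the future, each including the phases. Put
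\[
h=H(i_0\mid\cP),\qquad f=f(\PP)=H(i_0\mid\cP,X),
\]
and define $0<\cl<\ct$ as before. By stationarity, $h=\lim H(u_n)/n=H(i_{-1}\mid\cF)$. Hence
\begin{equation}\label{eq:sub}
I(u_n;\cP)=o(n),\qquad I(i_{-n}\dots i_{-1};\cF)=o(n).
\end{equation}
Backward Birkhoff averages show that the ergodic component is $\cP$-measurable. So $f(\PP)$ is the average of $f$ over the ergodic components.

An ergodic $\PP$ is called \emph{regular} if $f=(h-\cl)^+$. This is automatic if $h=0$. To state sufficient conditions, take $\om,\om'$ of law $\PP$ with the same phases and future, and with pasts that are independent given $\cF$. Let $V_\om,V_{\om'}$ be their leaves through $(x,y)$.
\begin{itemize}
\item[(S1)] With positive probability, $\liminf_{t\to x}|V_\om(t)-V_{\om'}(t)|/|t-x|^N>0$ for some $N$.
\item[(S2)] $X$ is not $\cP$-measurable, and $A_\om(x)\ne A_{\om'}(x)$ with positive probability.
\end{itemize}

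\section{Dimensions of the graph}

The following lemma is proved in Section \ref{sec:key}.

\begin{lemma}[Key lemma]\label{lem:key}
An ergodic measure satisfying {\rm(S1)} or {\rm(S2)} is regular.
\end{lemma}

The next two lemmas are deduced from it in Section \ref{sec:sep}.

\begin{lemma}\label{lem:gibbs}
Let $\nu$ be a Gibbs measure. In cases {\rm(a)} and {\rm(b)} of Theorem \ref{thm:C1}, let $Q$ be any ergodic measure on $\Theta(\vt)$. In case {\rm(c)}, let $Q$ be Haar measure on $\T^\Z$. Then $\nu\times Q$ is regular.
\end{lemma}

\begin{lemma}\label{lem:all}
Under the hypotheses of Theorem \ref{thm:an}, and for the Takagi functions of Corollary \ref{cor}, every ergodic measure on $\Sigma^\Z\times\Theta(\vt)$ is regular.
\end{lemma}

We now turn regularity into covering estimates, starting with the standard upper bound.

\begin{lemma}\label{lem:cover}
For $r\le|I_u|$, the graph of $W_\vt$ over $\J\cap I_u$ can be covered by $C(\lambda_u/r)(|I_u|/r)^{s_1-1}$ balls of radius $r$. Moreover, $\overline\dim_B\G W_{\vt|\J}\le\min\{s_1,s_2\}$.
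\end{lemma}

\begin{proof}
The equilibrium states $\nu_1,\nu_2$ for \eqref{eq:bowen} satisfy $\nu_1[v]\asymp|I_v|^{s_1-1}\lambda_v$ and $\nu_2[v]\asymp\lambda_v^{s_2}$. For $v\in\cU_r$, the graph over $I_v$ is covered by $C\lambda_v/r\asymp r^{-s_1}\nu_1[v]$ balls. Summing over the extensions $v$ of $u$ gives the first claim and the bound $s_1$. There are $O(r^{-s_2})$ minimal words with $\lambda_v\le r$, and each carries a piece of the graph of diameter $O(r)$. This gives the bound $s_2$.
\end{proof}

For a word $u$ of length $n$, let $\om^u$ be $\om$ with its future replaced by $u00\dots$, and put $\PP_{\om,u}=\frac1n\sum_{k<n}\delta_{\sigma^k\om^u}$. Given $K$ and $z\in\R$, call $u$ \emph{$K$-near $(\om,z)$} if $|X(\om^u)-z|\le K\lambda_u$. The next lemma follows the usual construction of invariant measures from fibres \cite{Fur,LW}.

\begin{lemma}\label{lem:count}
Fix $K$ and a continuous $\psi:\Omega\to\R$. Let $S_j$ be a non-empty set of words of length $n_j\to\infty$ which are $K$-near $(\om_j,z_j)$. Then some invariant $\PP$, a subsequential limit of convex combinations of the $\PP_{\om_j,u}$ with $u\in S_j$, satisfies
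\[
\limsup_j\frac1{n_j}\log\sum_{u\in S_j}2^{\,n_j\int\psi\,d\PP_{\om_j,u}}\le f(\PP)+\int\psi\,d\PP .
\]
\end{lemma}

\begin{proof}
Pass to a subsequence realising the upper limit, and drop the index $j$. Choose $u\in S$ with probability proportional to its summand. The logarithm of the sum is then $H(u)+n\,\E\int\psi\,d\PP_{\om,u}$. Put $z_k=(z-c_k)/\Lambda_k$, evaluated at $\om^u$. By \eqref{eq:coc},
\[
|z_k-X(\sigma^k\om^u)|\le CK(\max\lambda)^{n-k}.
\]
Choose $k$ uniformly in $[0,n)$. Along a subsequence, the law of $(\sigma^k\om^u,z_k)$ therefore converges to the law of $(\om,X(\om))$ under an invariant measure $\PP$.

Let $\xi$ consist of $z_k$ together with the past and the phases of $\sigma^k\om^u$. It is determined by $k$ and the first $k$ letters of $u$. So the chain rule gives $H(u)/n\le H(i_0(\sigma^k\om^u)\mid\xi)$. The conditional entropy of a digit, given a variable in a compact metric space, is upper semicontinuous in the joint law, as one sees by using finite partitions with null boundaries. Hence $\limsup H(u)/n\le f(\PP)$.
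\end{proof}

Balls enter through the following observation. Say that a word $u$ is \emph{close to} a ball $B$ if $I_u$ meets the horizontal projection of $B$ and the graph over $I_u$ comes within $\lambda_u$ of $B$.
\begin{itemize}
\item[$(*)$] Let $B$ have radius $R\le1$ and let $v$ have length $m$. There is a pair $(\om,z)$, with phases $\sigma^m\vt$, such that $u$ is $K$-near $(\om,z)$ whenever $vu$ is close to $B$ and $\lambda_{vu}\ge cR$. Here $K$ depends only on $c$.
\end{itemize}
Indeed, take $\om_0$ with phases $\vt$ and future beginning with $v$, and a point $z_0\in B\cap([0,1]\times\R)$. Then $|X(\om_0^{vu})-\pi_{\om_0}(z_0)|\le C\lambda_{vu}$. Apply \eqref{eq:coc} with $\om=\sigma^m\om_0$ and $z=(\pi_{\om_0}(z_0)-c_m)/\Lambda_m$.

\begin{lemma}\label{lem:lift}
Fix $\vt$ and an ergodic $\nu$. Let $\cK$ be a compact convex set of invariant measures on $\Omega$ on which $f\le(h(\nu)-\cl)^+$, where $\cl$ refers to $\nu$. Suppose that for $\nu$-almost every $i\in\Sigma^\Z$ the measures $\frac1{n-m}\sum_{m\le k<n}\delta_{\sigma^k(i,\vt)}$ approach $\cK$ whenever $n\to\infty$ with $m/n$ bounded away from $1$. Then the lift $\mu$ of $\nu$ is exact dimensional, of dimension $D(\nu)$.
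\end{lemma}

\begin{proof}
Write $h=h(\nu)$ and fix $\eps>0$. For $r=2^{-j}$, let $m=\lfloor(1-\eps)j/\ct\rfloor$ and $n=\lfloor(1-\eps)j/\cl\rfloor$. By the ergodic, Shannon--McMillan--Breiman and Egorov theorems, there is a set $E$ with $\nu(E)>1-\eps$ on which the approach to $\cK$ is uniform and, for all large $j$,
\[
|I_{u_m}|\ge r,\qquad\lambda_{u_n}\ge r,\qquad\nu[u_n]\le2^{-n(h-\eps)} .
\]
Consider the points of $E$ whose lifts lie in a given ball $B$ of radius $r$. They have $O(1)$ prefixes $v=u_m$. By $(*)$ and Lemma \ref{lem:count} with $\psi=0$, each $v$ has at most $2^{(n-m)((h-\cl)^++\eps)}$ extensions $u_n$ among them once $j$ is large, uniformly in $B$. Otherwise that lemma would produce a measure in $\cK$ with $f>(h-\cl)^+$. Since
\[
D(\nu)=\frac h\cl-(h-\cl)^+\Big(\frac1\cl-\frac1\ct\Big),
\]
the lift of $\nu_{|E}$ gives $B$ mass at most $Cr^{D(\nu)-O(\eps)}$. By the density theorem, and since $\eps$ is arbitrary, the lower local dimension of $\mu$ is at least $D(\nu)$ almost everywhere.

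Conversely, there are $2^{jh/\cl+o(j)}$ typical words of length $j/\cl$, and the graph over each is covered by $2^{o(j)}$ balls of radius $r$. There are $2^{jh/\ct+o(j)}$ typical words of length $j/\ct$, each requiring $2^{j(1-\cl/\ct)+o(j)}$ balls. So sets of $\mu$-measure arbitrarily close to $1$ have upper box dimension at most $D(\nu)$. This bounds the upper local dimension.
\end{proof}

\begin{lemma}\label{lem:unif}
Let $\J=\T$ and $d=s_1-1$. Suppose that all ergodic measures on $\Sigma^\Z\times\Theta(\vt)$ are regular, and fix $c,\eps>0$.
\begin{enumerate}
\item[(1)] For every ball $B$ of radius $R\le1$ we have $\sum|I_u|^{d+\eps}\le CR^{d+\eps}$. The sum is over all words $u$ close to $B$ with $|I_u|\le R$ and $\lambda_u\ge cR$.
\item[(2)] Let $\phi$ be Lipschitz and $r<R\le1$. Each $v\in\cU_R$ has at most $C(R/r)^{d+\eps}$ extensions $u\in\cU_r$ with $\min_{I_u}|W_\vt-\phi|\le\lambda_u$. Here $C$ depends on $\phi$ only through its Lipschitz constant.
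\end{enumerate}
\end{lemma}

\begin{proof}
(1) Every invariant measure with phases in the closure of $\{\sigma^m\vt:m\ge0\}$ is carried by $\Sigma^\Z\times\Theta(\vt)$. The variational principle gives $h-\cl\le d\ct$ for its ergodic components, so $f\le d\ct$ by regularity. Apply Lemma \ref{lem:count} with $\psi=-(d+\eps)\log|\tau'|$. It shows that the sum of $|I_u|^{d+\eps}$ over the words of length $n$ which are $K$-near $(\om,z)$ decays exponentially in $n$. The decay is uniform in $z$ and in all $\om$ with phases $\sigma^m\vt$, $m\ge0$. So the sum over all lengths is bounded. The words in (1) have $O(1)$ prefixes $v\in\cU_R$, and $(*)$ finishes the proof.

(2) There is $c_0>0$ such that $\lambda_u\ge C^{-1}|I_u|^{1/(1+c_0)}$ for all $u$. The graph of $\phi$ over $I_v$ lies in a ball of radius $O(R)$. Hence (1) gives the claim when $r\ge R^{1+c_0}$. The condition $\min_{I_u}|W_\vt-\phi|\le\lambda_u$ passes to prefixes, so we may iterate along the scales $R,R^{1+c_0},R^{(1+c_0)^2},\dots$. We may assume $R$ small. The constant lost in each complete step is then absorbed by doubling $\eps$.
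\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C1}]
Let $\nu$ be a Gibbs measure. In cases (a) and (b), let $\cK$ consist of the products $\nu\times Q$ with $Q$ invariant on $\Theta(\vt)$. If $\phi_1$ is a function of finitely many digits with mean zero and $\phi_2$ is continuous, then $\sum_{k<n}\phi_1(\sigma^ki)\phi_2(\sigma^k\vt)$ has bounded terms and variance $O(n)$, by exponential mixing. So it is almost surely $o(n)$, and the empirical measures in Lemma \ref{lem:lift} approach $\cK$. In case (c), the ergodic theorem gives the same for almost every $\vt$, with $\cK=\{\nu\times\text{Haar}\}$. Lemmas \ref{lem:gibbs} and \ref{lem:lift} now give the dimension of the lift.

If $s_1\ge1$, then $h(\nu_1)-\cl=(s_1-1)\ct\ge0$, so $D(\nu_1)=s_1$. Otherwise $P_\J(\log\lambda)<0$, so $s_2<1$ and $D(\nu_2)=s_2$. Lemma \ref{lem:cover} supplies the upper bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:an} and Corollary \ref{cor}]
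For any phases, the Fourier coefficient of the cosine series at $\ell^n$ has modulus $\lambda^n/2$. So the series is never Lipschitz, and Lemma \ref{lem:all} applies in all cases.

For (iii), use Lemma \ref{lem:lift} with $\cK$ the set of all invariant measures on $\Sigma^\Z\times\Theta(\vt)$ with first marginal $\nu$. Their ergodic components have the same marginal and satisfy $h\le h(\nu)$. Taking $\nu=\nu_1$ gives $\dim_H\G W_\vt\ge s_1$. Statement (ii) follows from Lemma \ref{lem:unif}(2).

It remains to show $\dim_A\G W_\vt\le s_1$. Let $B$ be a ball of radius $R\le1$ and let $r<R$. Consider the minimal words $u$ such that $|I_u|\le R$ and at least one of $|I_u|\le r$ and $\lambda_u\le R$ holds. By minimality, $\lambda_u\ge cR$ and $|I_u|\ge cr$. The part of the graph over $I_u$ which lies in $B$ is covered by $C(R/r)(|I_u|/r)^{d+\eps}$ balls of radius $r$. This is clear if $|I_u|\le r$, and otherwise it follows from Lemma \ref{lem:cover}. By Lemma \ref{lem:unif}(1), the total number of balls is at most $C(R/r)^{s_1+\eps}$.
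\end{proof}

\section{Occupation measure}

In this section we prove Theorem \ref{thm:occ}. Write $s=s_1$ and $\beta=1/(\ell\lambda)$, and let the digits be independent and uniform. Here $A_\om=0$ and $B_\om(t)=-\sum_{n\ge1}\beta^ng'(t_n)$, which is uniformly Lipschitz in $t$. Let $m_t$ be the law of $B_\om(t)$.

We use the following theorem of Ren \cite{Ren}. If $\phi$ is analytic on $\T$ and $0<\beta<1$, then the SRB measure of $(t,z)\mapsto(\ell t,\beta z+\phi(t))$ either is supported on an analytic graph or has dimension $\min\{2,1+\log\ell/\log(1/\beta)\}$. For $\phi=-\beta g'$ this measure is $dm_t\,dt$. In the first alternative $B_\om$ does not depend on $\om$, and $W$ is Lipschitz by Lemma \ref{lem:rigid} below. So the dimension is $2$.

\begin{lemma}\label{lem:slope}
For every $\eps>0$ there is $c>0$ with the following property. For all $t$ and $\eta\in(0,1)$, one can remove mass $O(\eta^c)$ from $m_t$ so that the rest gives mass $O(\eta^{1-\eps})$ to each interval of length $\eta$.
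\end{lemma}

\begin{proof}
For a large constant $C_1$, let $G_M(\om)=m_x\{z:|z-B_\om(x)|\le C_1\beta^M\}$, so that $G_M\ge\ell^{-M}$. Since $dm_t\,dt$ has dimension $2$ and $B_\om$ is Lipschitz, the mean entropy of $m_t$ at scale $\beta^M$ is $(1-o(1))M\log(1/\beta)$. Fix $M$ with $\E\log G_M<(1-\eps)M\log\beta$. The function $\log G_M$ is upper semicontinuous, so it lies below a function of finitely many digits whose mean satisfies the same inequality. By Hoeffding's inequality, for every fixed future,
\begin{equation}\label{eq:good}
\prod_{j<N}G_M(\sigma^{-jM}\om)\le C\beta^{(1-\eps)MN}
\end{equation}
outside a set of pasts whose measure is exponentially small in $N$.

Fix an interval $E$ of length $\beta^{MN}$, and reveal the past in blocks of $M$ digits. Call a finite past \emph{alive} if some continuation has $B_\om(x)\in E$. Let $p_j$ be the proportion of alive one-block extensions of the first $j$ blocks. By induction on $N$, the integral of $\prod_{j<N}p_j^{-1}$ over the alive pasts with $N$ blocks is at most $1$. If $B_\om(x)\in E$, then $p_j\le G_M(\sigma^{-jM}\om)$ by the choice of $C_1$. So the pasts which satisfy \eqref{eq:good} and $B_\om(x)\in E$ have measure at most $C\beta^{(1-\eps)MN}$.
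\end{proof}

Let $\varphi$ be smooth and compactly supported with integral $1$. Write $\varphi_\delta=\delta^{-1}\varphi(\cdot/\delta)$, and put $\psi=\varphi-\varphi_2$. Moving the mass of a probability measure $\varrho$ by at most $\eta$ changes $\|\psi_\delta*\varrho\|_1$ by $O(\eta/\delta)$. Let $\mu$ be the lift of Lebesgue measure and $\varrho_\om$ its image under $\pi_\om$. The next proof adapts Falconer's Fourier estimate for projections \cite{Fal}.

\begin{lemma}\label{lem:gain}
There is $c>0$ such that $\E\|\psi_\delta*\varrho_\om\|_1\le C\delta^c$.
\end{lemma}

\begin{proof}
Lemma \ref{lem:unif}(1), applied to the words with $\lambda_u\asymp R$, shows that balls of radius $R$ have $\mu$-mass $O(R^{s-\eps})$. Put $r=\delta^{2/3}$ and $\eta=\delta/r$. Split $\mu$ into its restrictions $\mu_Q$ to $O(r^{-s})$ grid squares $Q$ of side $r$, and let $x_Q$ be the abscissa of the left side of $Q$. On $Q$, up to an additive constant and an error $O(r^2)$, the map $\pi_\om$ equals $p_a(t,z)=z-a(t-x_Q)$ with $a=B_\om(x_Q)$. Writing $\Phi_Q(a)=\psi_\delta*p_a\mu_Q$, we get
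\begin{equation}\label{eq:lin}
\E\|\psi_\delta*\varrho_\om\|_1\le\sum_Q\int\|\Phi_Q(a)\|_1\,dm_{x_Q}(a)+C\eta .
\end{equation}

Let $\mu'$ be a signed measure with $|\mu'|\le\mu_Q$. The bound on balls gives $\int_{|\zeta|\le T}|\widehat{\mu'}|^2\le CT^{2-s+\eps}\mu(Q)$ for $T\ge1$. Since $\widehat\psi(0)=0$, Plancherel's theorem and the substitution $\zeta=(-a\xi,\xi)$ yield
\[
\int_{|a|\le C}\|\psi_\delta*p_a\mu'\|_2^2\,da\le C\delta\int_{\R^2}\frac{|\widehat{\mu'}(\zeta)|^2}{(1+\delta|\zeta|)^{10}}\,d\zeta\le C\delta^{s-1-\eps}\mu(Q).
\]
This applies to $\Phi_Q$. It also applies to $\eta\,\partial_a\Phi_Q$, with $\psi'$ in place of $\psi$ and $\mu'=r^{-1}(t-x_Q)\mu_Q$. On an interval of length $\eta$, the maximum of $\|\Phi_Q\|_2^2$ is at most a constant times the mean of $\|\Phi_Q\|_2^2+\|\eta\,\partial_a\Phi_Q\|_2^2$. So the integral of $\|\Phi_Q\|_2^2$ against the part of $m_{x_Q}$ retained in Lemma \ref{lem:slope} is $O(\delta^{s-1-2\eps}\mu(Q))$.

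Finally, $\Phi_Q(a)$ is supported in an interval of length $O(r)$, and $\sum_Q\mu(Q)^{1/2}\le Cr^{-s/2}$. By the Cauchy--Schwarz inequality, \eqref{eq:lin} is $O(\eta^{(s-1)/2}\delta^{-\eps}+\eta^c+\eta)$. Take $\eps$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:occ}]
For a word $u$ of length $k$, let $\varrho_u$ be the image of Lebesgue measure under $W_u=\lambda^{-k}W\circ\rho_u$. The functions $W_u-W$ are uniformly Lipschitz. So Lemma \ref{lem:unif}(2) shows that $\varrho_u$ gives mass $O(\delta^{1-\eps})$ to intervals of length $\delta$. Thus $\|\psi_\delta*\varrho_u\|_\infty\le C_\eps\delta^{-\eps}$.

The measure $\varrho_u$ is the average, over the words $v$ of length $n$, of the measures $\varrho_{uv}$ scaled by $\lambda^n$. If the past of $\om$ ends in $v$, then $W_{uv}(t)$ equals $\pi_\om(t,W(t))$ up to an additive constant and an error $O(\beta^n)$. Choose $n$ so that $\delta'=\delta\lambda^{-n}\asymp\beta^{n/2}$. By Lemma \ref{lem:gain},
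\[
\|\psi_\delta*\varrho_u\|_1\le\E\|\psi_{\delta'}*\varrho_\om\|_1+C\beta^n/\delta'\le C\delta^{c'}
\]
for some $c'>0$. Interpolating, we see that $\varrho_u=\varphi*\varrho_u+\sum_{j\ge1}\psi_{2^{-j}}*\varrho_u$ converges in $L^q$ for each $q<\infty$, with norm bounded independently of $u$. The empty word gives the first claim.

Let $\varrho_u^*$ be the Hardy--Littlewood maximal function of $\varrho_u$. The $\ell$-adic square of level $n$ containing $(x,W(x))$ has $\mu$-mass at most $2\ell^{-ns}\varrho_u^*(W_u(\tau^nx))$, where $u=u_n$. Given $u$, the variable $W_u(\tau^nx)$ has law $\varrho_u$, and $\int(\varrho_u^*)^q\,d\varrho_u\le C_q$. Take $q>1/\eps$. By the Borel--Cantelli lemma, for almost every $x$ the mass is eventually at most $2\ell^{-ns}n^\eps$. The mass distribution principle finishes the proof.
\end{proof}

\section{Separation of leaves}\label{sec:sep}

\begin{lemma}\label{lem:rigid}
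Let $\J=\T$ and $\tau'>0$, and let $\Theta=\sigma\Theta$ be a set of phase sequences for which $A_\om$ and $B_\om$ do not depend on the digits. Then $W_\vt$ is Lipschitz for every $\vt\in\Theta$.
\end{lemma}

\begin{proof}
Put $U_\vt(t)=\pi_\om(t,W_\vt(t))$ and $e(\vt)=U_\vt(1)-U_\vt(0)$. By \eqref{eq:coc}, the increment of $U_\vt$ over an interval $I_u$ of level $n$ is $e(\sigma^n\vt)$ times a positive factor comparable to $\lambda_u$. These intervals tile $[0,1]$. So $|e(\sigma^{-n}\vt)|\asymp|e(\vt)|\sum_u\lambda_u\ge c\kappa_0^{-n}|e(\vt)|$. Since $e$ is bounded, it vanishes. Hence $U_\vt$ is constant and $W_\vt$ is a leaf.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:gibbs}]
The measure $\nu$ is mixing, so $\nu\times Q$ is ergodic. Moreover, $\nu$ is equivalent to the product of its past and future marginals, which have full support. Suppose that (S1) and (S2) both fail. By continuity, the following hold for all phases in $\operatorname{supp}Q$. Since (S1) fails, the slope $A_\om W_\vt+B_\om$ is independent of the past at each point of $\J$. Since (S2) fails, either $X$ is independent of the future, or $A_\om$ is independent of the past on $\J$. So one of two alternatives holds throughout $\operatorname{supp}Q$:
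\begin{itemize}
\item[(I)] $W_\vt$ agrees on $\J$ with a leaf;
\item[(II)] on $\J$, neither $A_\om$ nor $B_\om$ depends on the digits.
\end{itemize}
Both are excluded by the hypotheses in case (a), using Lemma \ref{lem:rigid}, and in case (b), using \eqref{eq:rec}.

In case (c), choose $m\ne0$ with $\widehat g(m)\ne0$. Under (I), the functions $W_{\vt|\J}$ are uniformly Lipschitz. Taking the $m$-th Fourier coefficient in $\vt_n$, so are the functions $\lambda^n(x)e^{2\pi\mathrm im\tau^nx}$ on $\J$. This is impossible, because for $u$ of length $n$ they oscillate by at least $c\lambda_u$ on $\J\cap I_u$.

Under (II), put $Z(t)=(A(t)-2\pi\mathrm im)e^{2\pi\mathrm imt}$ and fix $t_0\in\J$. By \eqref{eq:AB}, the $m$-th Fourier coefficient of $B_\om(t_0)$ in $\vt_{-n}$ is a non-zero real multiple of $\widehat g(m)Z(t_n)$. So $\arg Z$ is constant modulo $\pi$ on the set of $n$-th preimages of $t_0$. Letting $n\to\infty$, it is constant modulo $\pi$ on $\J$. If $\lambda$ is constant, then $A=0$, and this forces $\J$ to be finite. If $\J=\T$, it is also impossible, since $\arg(A-2\pi\mathrm im)$ varies by less than $\pi$ on $[0,1]$.
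\end{proof}

The next proof extends to non-linear $\tau$, variable $\lambda$ and phases the distinctness of the foliations of different pasts, which is used in \cite{RS}.

\begin{proof}[Proof of Lemma \ref{lem:all}]
Let $\PP$ be ergodic with $h>0$, and suppose that (S1) fails. We derive a contradiction. In this proof $\vt$ denotes the phases of $\om$.

For the Takagi function, the leaves are lines of slope $B_\om=\sum_{n\ge1}(2i_{-n}-1)\beta^n$, where $\beta=1/(2\lambda)$. The failure of (S1) makes $B_\om$ measurable with respect to $\cF$. By \eqref{eq:sub}, its entropy at scale $\beta^n$ is then $o(n)$. But Jordan and Rapaport \cite{JR} proved that, under exponential separation, the image of an ergodic measure under this coding has dimension $\min\{1,h/\log(1/\beta)\}$, which is positive.

Now let the data be analytic. Lift $\tau$ to $\R$ with $\tau(0)=0$, and put $\rho_i(t)=\tau^{-1}(t+i)$. The series \eqref{eq:AB} converge uniformly on a complex strip around $\R$. So $A_\om$ and $B_\om$ are bounded on $\R$, and the leaves are analytic on $\R$. The failure of (S1) therefore gives, almost surely, $V_\om=V_{\om'}=:V$, and hence
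\begin{equation}\label{eq:common}
(A_\om-A_{\om'})V+B_\om-B_{\om'}=0\quad\text{on }\R .
\end{equation}

Suppose that $A_\om\ne A_{\om'}$ for some such pair. The difference is a uniform limit of periodic functions, so it is bounded away from zero on an arithmetic progression. By \eqref{eq:common}, $V$ is bounded on that progression. By its differential equation, it is bounded on $\R$. Its image under $F^n_{\sigma^{-n}\om}$ is a leaf within $O((\max\lambda)^n)$ of $W_{\sigma^{-n}\vt}$. These leaves are uniformly bounded, hence uniformly Lipschitz. So $W_{\vt'}$ is Lipschitz for any limit point $\vt'$ of $\sigma^{-n}\vt$, contrary to strong non-degeneracy. Thus $A_\om=A_{\om'}$ and $B_\om=B_{\om'}$ almost surely.

The circle map $\tau$ is topologically conjugate to $t\mapsto\ell t$. Through the conjugacy, the backward orbit $(t_n\bmod1)_{n\ge0}$ becomes a point of the compact group
\[
\mathbb S=\{(z_n)_{n\ge0}:z_n\in\T,\ \ell z_{n+1}=z_n\}.
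\]
For a fixed past, these points form a dense line as $t$ runs through $\R$. Let $T$ be the automorphism $z\mapsto\ell z$. The subgroup $K=\{z_0=0\}$ is the group of $\ell$-adic integers, which is torsion free. By \eqref{eq:AB}, $A$ and $B$ define continuous functions on $\mathbb S$ for each $\vt$. We show that $\Phi=A$, and then $\Phi=B$, is $K$-invariant. In both cases \eqref{eq:rec} has the form
\begin{equation}\label{eq:Phi}
\Phi_{\sigma\vt}(Tz)=a(z_0)\Phi_\vt(z)+b_\vt(z_0),\qquad a>0,
\end{equation}
where for $B$ we use the conclusion for $A$.

As $H(i_{-1}\mid\cF)=h>0$, we have $i_{-1}\ne i'_{-1}$ with positive probability. On that event, by density of the line, $\Phi_\vt$ has a period $q\in K$ with $q_1\ne0$. By ergodicity, for almost every $\vt$ there are infinitely many $n>0$ such that $\Phi_{\sigma^n\vt}$ has such a period $q^{(n)}$. Fix $k\in K$. By \eqref{eq:Phi}, the open set
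\[
O=\{z:\Phi_\vt(z+k)>\Phi_\vt(z)\}=\{z:\Phi_{\sigma^n\vt}(T^nz+T^nk)>\Phi_{\sigma^n\vt}(T^nz)\}
\]
is invariant under translation by each $T^{-n}q^{(n)}$.

These elements generate a dense subgroup. Indeed, if a character $z\mapsto e^{2\pi\mathrm imz_j}$ is trivial on all of them, then $mq^{(n)}_l=0$ for $l\le n$. A limit point $q\in K$ of the $q^{(n)}$ then satisfies $q\ne0$ and $mq=0$, so $m=0$. Consequently $O$ is empty or equal to $\mathbb S$. It misses the maximum points of $\Phi_\vt$, so it is empty. As this holds for all $k\in K$, the function $\Phi_\vt$ is $K$-invariant.

Thus, for almost every $\vt$, neither $A_\om$ nor $B_\om$ depends on the digits. Lemma \ref{lem:rigid} now contradicts strong non-degeneracy.
\end{proof}

\section{Proof of Lemma \ref{lem:key}}\label{sec:key}

Fix an ergodic $\PP$ and put $\gamma=(h-f)/\cl$. Let $\zeta$ be uniform on $[0,1]$ and independent of everything else. Like the phases, it is included in every conditioning. For a real random variable $Z$ and $t\ge0$, let $[Z]_t$ be the cell of the grid $\zeta+2^{-\lfloor t\rfloor}\Z$ which contains $Z$.

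For a discrete variable $Z$, let $\iota(Z\mid\cA)$ be the information function, that is, $-\log\PP(Z=z\mid\cA)$ evaluated at $z=Z$. Its mean is $H(Z\mid\cA)$. The chain rule gives
\begin{equation}\label{eq:I1}
\E|\iota(Z\mid\cA)-\iota(Z'\mid\cA)|\le H(Z\mid Z',\cA)+H(Z'\mid Z,\cA).
\end{equation}
If $\cA\subseteq\cB$, then $\E\,2^{\iota(Z\mid\cB)-\iota(Z\mid\cA)}\le1$, and hence
\begin{equation}\label{eq:I2}
\E\big(\iota(Z\mid\cB)-\iota(Z\mid\cA)\big)^+\le1,\qquad
\E|\iota(Z\mid\cB)-\iota(Z\mid\cA)|\le I(Z;\cB\mid\cA)+2 .
\end{equation}
Error terms in identities between information functions are meant in $L^1$.

\subsection*{One past}
The first lemma is an entropy form of the Ledrappier--Young relation; compare \cite{Led,FH}.

\begin{lemma}\label{lem:LY}
Uniformly for $0\le t,a\le Cn$,
\[
\iota([X]_t\mid\cP,u_a)=\gamma(t-a\cl)^++o(n).
\]
In particular, $0\le\gamma\le1$. If $\gamma=0$, then $X$ is $\cP$-measurable.
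\end{lemma}

\begin{proof}
By \eqref{eq:coc}, conditioning on $(\cP,u_k,X)$ is the same as conditioning on the past and the value of $X$ at time $k$. So the chain rule and the ergodic theorem give
\begin{equation}\label{eq:birk}
\iota(u_m\mid\cP)=mh+o(m),\qquad\iota(u_m\mid\cP,X)=mf+o(m).
\end{equation}
First let $a=0$ and $m=\lfloor t/\cl\rfloor$. We have
\[
\iota([X]_t\mid\cP)=\iota(u_m\mid\cP)-\iota(u_m\mid\cP,[X]_t)+\iota([X]_t\mid\cP,u_m).
\]
The last term is $o(t)$, since $\log\Lambda_m=-t+o(t)$ in $L^1$.

The middle term has mean $\sum_{k<m}H(i_k\mid\cP,u_k,[X]_t)$. For $k\le(1-\eps)m$, the conditioning locates $X\circ\sigma^k$ in an interval whose length tends to $0$ in probability, uniformly in $k$. Approximate the conditional law of $i_0$ given $(\cP,X)$ in $L^1$ by a continuous function of the past, the phases and $X$. It follows that these summands are $f+o(1)$. So the mean is $mf+o(m)$. By \eqref{eq:I2} and \eqref{eq:birk}, the middle term itself is $mf+o(m)$. This proves the case $a=0$.

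Given $(\cP,u_a)$, the cells $[X]_t$ and $[X\circ\sigma^a]_{(t-a\cl)^+}$ determine each other up to entropy $o(n)$, by \eqref{eq:coc}. The general case thus follows from \eqref{eq:I1}. As $X$ is bounded, $\gamma\le1$.

If $\gamma=0$, then $I(u_m;X\mid\cP)=m(h-f)=0$ for all $m$. Given $\cP$, the variable $X$ is then both independent of the future and a function of it, so it is constant.
\end{proof}

Next we need the same growth rate in most windows of bounded length. This is the analogue of uniform entropy dimension in \cite{Hoc}.

\begin{lemma}\label{lem:window}
Let $j_{k,M}=\iota([X]_{k+M}\mid\cP,[X]_k)$. Then
\[
\limsup_{N\to\infty}\frac1N\sum_{k<N}\E|j_{k,M}-\gamma M|=o(M)\qquad(M\to\infty).
\]
\end{lemma}

\begin{proof}
Let $m_k$ be the first $m$ with $\lambda_{u_m}\le2^{-k}$, and let $v=u_{m_k}$. Given $(\cP,v)$, the cell $[X]_k$ takes $O(1)$ values. Also, $[X]_{k+M}$ and $[X\circ\sigma^{m_k}]_M$ determine each other up to $O(1)$ choices. Hence
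\[
\iota([X]_{k+M}\mid\cP,v,[X]_k)=\iota([X]_M\mid\cP)\circ\sigma^{m_k}+O(1).
\]
Put $e_M=|\iota([X]_M\mid\cP)-\gamma M|$. By \eqref{eq:I2}, $\E(\gamma M-j_{k,M})^+\le\E(e_M\circ\sigma^{m_k})+O(1)$. We have $m_k=O(k)$, and each integer equals $m_k$ for $O(1)$ values of $k$. So the average of the right side over $k<N$ is $O(\E e_M+1)$, which is $o(M)$ by Lemma \ref{lem:LY}. By telescoping, the average of $\E j_{k,M}$ tends to $\gamma M$. The two facts together give the claim.
\end{proof}

\subsection*{Two pasts}
Let $(\om,\om')$ be the pair from (S1) and (S2), and let $X'=X(\om')$. We have $\pi_{\om'}(t,\cdot)=p(t)\pi_\om(t,\cdot)+q(t)$, and so
\begin{equation}\label{eq:pq}
X'=p(x)X+q(x),\qquad p(t)=\exp\int_0^t(A_\om-A_{\om'}).
\end{equation}
The functions $p,1/p,q$ are uniformly bounded and uniformly Lipschitz.

Choose $C_0>1/\cl$ so large that, with $L=\lceil C_0n\rceil$, the digits outside $[-L,L)$ affect $x,y,A_\om,B_\om$ by $O(2^{-3n})$ only. Let $w,w'$ be the last $L$ digits of the two pasts, and put
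\[
\cS=\sigma(w,w'),\qquad\cB=\cP\vee\sigma(w').
\]
By conditional independence and \eqref{eq:sub},
\begin{equation}\label{eq:w}
I(\cF;w'\mid\cP)=H(w'\mid\cP)-H(w'\mid\cF)\le I(w';\cF)=o(n).
\end{equation}
Consequently
\[
I(u_L,[X]_{2n};\cB\mid w)\le I(u_L;\cB)+O(1)\le I(u_L;\cP)+I(\cF;w'\mid\cP)+O(1)=o(n).
\]
Both $\cP$ and $\cS$ lie between $\sigma(w)$ and $\cB$. So \eqref{eq:I2} and Lemma \ref{lem:LY} give, for $t\le2n$ and $a\le L$,
\begin{equation}\label{eq:main}
\iota([X]_t\mid\cA,u_a)=\gamma(t-a\cl)^++o(n),\qquad\cA\in\{\cP,\cB,\cS\}.
\end{equation}
By symmetry, the case $\cA=\cS$ also holds for $X'$.

\begin{lemma}\label{lem:drift}
If $\gamma<1$, then $H([X']_n\mid\cS,[X]_n)=o(n)$.
\end{lemma}

\begin{proof}
Fix $\eps,\eta>0$ with $1/\eps$ and $\eps/\eta$ integers and $3\eta<\eps\min\{1,\ct/\cl-1\}$. Put $b=\lceil3\eta n/\ct\rceil$ and $\cH=\cS\vee\sigma(u_b)$. For $s\in\{\eps,\eps+\eta,\dots,1-\eta\}$, let $k_0=\lfloor sn\rfloor$ and $k_1=\lfloor(s+\eta)n\rfloor$. We shall prove
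\begin{equation}\label{eq:goal}
H([X']_{k_1}\mid\cH,[X]_{k_1},[X']_{k_0})=o(n).
\end{equation}
Summing over $s$ then bounds the entropy in the lemma by $b\log\ell+\eps n+o(n)=O(\eps n)$, which suffices.

\emph{Step 1: the projections differ by a translation.} Let $a=\lfloor sn/\cl\rfloor\ge b$ and $u=u_a$. Up to $O(2^{-3n})$, we may replace $p,q$ in \eqref{eq:pq} by $\cS$-measurable functions, obtained by truncating the pasts. Let $x_a,x_b$ be the left endpoints of $I_u,I_{u_b}$. Let $X_a$ be an $(\cS,u)$-measurable approximation to $X$ with error $O(\lambda_u+2^{-3n})$. Put
\[
\Delta=\frac{(p(x_a)-p(x_b))X_a+q(x_a)}{p(x_b)},\qquad Y=X+\Delta .
\]
Then $\Delta$ is a bounded function of $(\cH,u)$, and
\[
X'-p(x_b)Y=O\big(|I_{u_b}|\lambda_u+|I_u|+2^{-3n}\big).
\]
By the choice of $\eta$ and $b$, this is $O(2^{-(s+2\eta)n})$ with probability tending to $1$. So for $t\le k_1$, given $\cH$, the cells $[X']_t$ and $[Y]_t$ determine each other up to entropy $o(n)$.

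\emph{Step 2: both are locally independent of $u$.} Let $Z$ be $X$ or $Y$. By \eqref{eq:main}, both $H([Z]_{k_1}\mid\cH,[Z]_{k_0})$ and $H([Z]_{k_1}\mid\cH,u,[Z]_{k_0})$ equal $\gamma\eta n+o(n)$. By the chain rule,
\[
\sum_{k_0\le k<k_1}I([Z]_{k+1};u\mid\cH,[Z]_k)=o(n).
\]
From now on, all probabilities, means and entropies involving $k$ are averaged over $k_0\le k<k_1$. For each fixed $M$ we obtain
\begin{equation}\label{eq:indep}
I([Z]_{k+M};u\mid\cH,[Z]_{k-M})\to0\qquad(n\to\infty).
\end{equation}

Likewise, $H([X]_{k_1}\mid\cA,[X]_{k_0})=\gamma\eta n+o(n)$ for each of $\cA=\cP$, $\cH$ and $\cB\vee\sigma(u_b)$. The last of these contains the other two. By the chain rule and \eqref{eq:I2}, the three functions $\iota([X]_k\mid\cA,[X]_{k-M})$ are therefore within $4+o(1)$ of each other in $L^1$. Lemma \ref{lem:window} now gives
\begin{equation}\label{eq:win}
\limsup_{n\to\infty}\E\big|\iota([X]_k\mid\cH,[X]_{k-M})-\gamma M\big|=o(M).
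\end{equation}

\emph{Step 3: the translation cannot branch.} Let $(\tilde u,\tilde X)$ be a copy of $(u,X)$, conditionally independent of it given $(\cH,[X]_k,[\Delta]_k)$. A tilde marks the quantities of the copy. Put $\delta=\Delta-\tilde\Delta$, so that $|\delta|\le2^{-k}$. We claim that for every fixed $j$,
\begin{equation}\label{eq:nobranch}
\PP(|\delta|\ge2^{-k-j})\to0 .
\end{equation}
Suppose instead that this probability is at least $c_1>0$ along a subsequence. Fix $\xi>0$ small compared with $c_1$, and then $M$ large.

Let $Q=[X]_{k-M}$ and $Q'=[Y]_{k-M}$. Let $m$ and $m_u$ be the laws of $X$ given $(\cH,Q)$ and $(\cH,Q,u)$. Let $m'$ and $m_u'$ be the laws of $Y$ given $(\cH,Q')$ and $(\cH,Q',u)$. By \eqref{eq:indep} and Pinsker's inequality, the total variation distance between $m$ and $m_u$ on the cells of level $k+M$ tends to $0$ in probability. The same holds for $m'$ and $m_u'$, and for the copy. Treating $Q,Q'$ as fixed intervals, put
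\[
\kappa=\frac{\PP(X\in Q\mid\cH,u)}{\PP(Y\in Q'\mid\cH,u)} .
\]
The interval $Q'-\Delta$ lies in the union of $Q$ and its two neighbours, so $\E\kappa^{-1}\le3$.

Discard an event of probability $O(\xi)$. We may then assume that $\kappa,\tilde\kappa\ge\xi$. Since the grid is random, we may also assume that $X$ and $Y$ are at distance at least $10\xi2^{M-k}$ from the endpoints of $Q$ and $Q'$ respectively. The copy then has the same cells $Q,Q'$. For every interval $E$ contained in the $5\xi2^{M-k}$-neighbourhood of $X$,
\[
m_u'(E+\Delta)=\kappa\,m_u(E),\qquad m'_{\tilde u}(E+\Delta)=\tilde\kappa\,m_{\tilde u}(E+\delta).
\]
Let $E^{(l)}$ denote $E$ enlarged by $l2^{-k-M}$ on each side. If $\tilde\kappa\le\kappa$, then
\begin{align*}
m(E)&\le m_u(E^{(1)})+o(1)=\kappa^{-1}m_u'(E^{(1)}+\Delta)+o(1)\\
&\le\kappa^{-1}m'_{\tilde u}(E^{(2)}+\Delta)+o(1)\le m_{\tilde u}(E^{(2)}+\delta)+o(1)\le m(E^{(3)}+\delta)+o(1),
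\end{align*}
as long as $E^{(3)}$ lies in that neighbourhood. The errors are uniform in $E$ and tend to $0$ in probability. If $\tilde\kappa>\kappa$, exchange the two copies to get the same inequality with $-\delta$.

Start with $E=[X]_k$ and iterate $R=\lfloor\xi2^M\rfloor$ times. This gives $R$ intervals of length at most $3\cdot2^{-k}$, with centres spaced by $|\delta|$, each of $m$-mass at least $m([X]_k)-o(1)$. If $|\delta|\ge2^{-k-j}$, no point lies in more than $2^{j+2}$ of them. Hence $m([X]_k)\le2^{j+2}/R+o(1)$. So for large $n$, with probability at least $c_1/2$,
\[
\iota([X]_k\mid\cH,[X]_{k-M})\ge M-C(\xi,j).
\]
Since $\gamma<1$, this contradicts \eqref{eq:win} for large $M$. Thus \eqref{eq:nobranch} holds.

\emph{Step 4: summation over scales.} Conditioning further on $\tilde\Delta$ does not change the left side of the next inequality. Therefore
\[
H([\Delta]_{k+j}\mid\cH,[X]_k,[\Delta]_k)\le1+\log3+j\,\PP(|\delta|\ge2^{-k-j})\le3+o(1).
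\]
Sum over the best residue class of $k$ modulo $j$. This gives
\[
H([\Delta]_{k_1}\mid\cH,[X]_{k_1},[\Delta]_{k_0})\le3\eta n/j+o(n).
\]
As $j$ is arbitrary, the left side is $o(n)$. Since $Y=X+\Delta$, Step 1 turns this into \eqref{eq:goal}.
\end{proof}

\begin{proof}[Conclusion of the proof of Lemma \ref{lem:key}]
Since $\gamma\le1$, we have $f\ge(h-\cl)^+$, with equality if $\gamma=1$ or $f=0$. Suppose that $\gamma<1$ and $f>0$. Let
\[
\cZ=\cS\vee\sigma\big([X]_n,[X']_n,u_{\lfloor\sqrt n\rfloor}\big),
\]
and let $m=\lfloor cn\rfloor$ for a fixed $c>0$. By \eqref{eq:w} and Lemma \ref{lem:drift}, $I(u_m;\cZ\mid\cP,X)=o(n)$. So \eqref{eq:I2} and \eqref{eq:birk} give $\iota(u_m\mid\cP,X,\cZ)=mf+o(n)$. By \eqref{eq:I2} again, $\iota(u_m\mid\cZ)\ge mf/2$ with probability tending to $1$.

Take a copy of $(\om,\om')$ which is conditionally independent given $\cZ$, and mark its quantities by a tilde. Intervals of level $m$ have length at least $2^{-Cm}$, so at most four of them come within $2^{-Cm}$ of $\tilde x$. By the preceding bound, the probability that $I_{u_m}$ is one of these tends to $0$. Since $c$ is arbitrary, for every $\eps>0$ we have, with probability tending to $1$,
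\begin{equation}\label{eq:spread}
2^{-\eps n}\le|x-\tilde x|\le C\kappa_0^{\sqrt n}.
\end{equation}
On the other hand, the two copies share $w,w',[X]_n$ and $[X']_n$. Hence
\begin{equation}\label{eq:both}
\pi_\om(\tilde x,\tilde y)=X+O(2^{-n}),\qquad\pi_{\om'}(\tilde x,\tilde y)=X'+O(2^{-n}).
\end{equation}

Assume (S1). For some fixed $c,N>0$, with positive probability, $|V_\om(t)-V_{\om'}(t)|\ge c|t-x|^N$ whenever $|t-x|\le c$. But \eqref{eq:both} gives $|V_\om(\tilde x)-V_{\om'}(\tilde x)|=O(2^{-n})$. This contradicts \eqref{eq:spread} for $\eps<1/N$.

Assume (S2). Then $\gamma>0$ by Lemma \ref{lem:LY}, and $p'(x)\ne0$ with positive probability. By \eqref{eq:pq} and \eqref{eq:both},
\begin{equation}\label{eq:fix}
(p(x)-p(\tilde x))X+q(x)-q(\tilde x)=O(2^{-n}).
\end{equation}
Choose $s,\eps$ with $\cl/\ct<s<1-\eps$, and put $a=\lfloor sn/\cl\rfloor$ and $t=(1-\eps)n$. With probability tending to $1$, the data $(\cS,u_a,\tilde u_a)$ determine the coefficients in \eqref{eq:fix} up to $O(2^{-n})$. By \eqref{eq:spread}, with probability bounded away from zero, $|p(x)-p(\tilde x)|\ge c2^{-\eps n}$. These data then confine $[X]_t$ to a list of $O(1)$ cells. So
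\[
\iota_n:=\iota([X]_t\mid\cS,u_a,\tilde u_a,[X]_{sn})
\]
is bounded with probability bounded away from zero.

However, conditional independence, \eqref{eq:main} and Lemma \ref{lem:drift} give
\[
I([X]_t;\tilde u_a\mid\cS,u_a,[X]_{sn})\le I(\cZ,u_a;\tilde u_a\mid\cS,[X]_{sn})=I(\cZ;u_a\mid\cS,[X]_{sn})=o(n).
\]
By \eqref{eq:I2} and \eqref{eq:main}, it follows that $\iota_n=\gamma(1-\eps-s)n+o(n)$ in $L^1$. As $\gamma>0$, this is a contradiction.
\end{proof}

\begin{thebibliography}{LPTX26}

\bibitem[ABK23]{ABK} R. Anttila, B. B\'ar\'any and A. K\"aenm\"aki. Slices of the Takagi function. arXiv:2305.08181.

\bibitem[BBR14]{BBR} K. Bara\'nski, B. B\'ar\'any and J. Romanowska. On the dimension of the graph of the classical Weierstrass function. \emph{Adv. Math.} 265, 2014.

\bibitem[Bed89]{Bed} T. Bedford. The box dimension of self-affine graphs and repellers. \emph{Nonlinearity} 2, 1989.

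\bibitem[BHR19]{BHR} B. B\'ar\'any, M. Hochman and A. Rapaport. Hausdorff dimension of planar self-affine sets and measures. \emph{Invent. Math.} 216, 2019.

\bibitem[BQ11]{BQ} Y. Benoist and J.-F. Quint. Mesures stationnaires et ferm\'es invariants des espaces homog\`enes. \emph{Ann. of Math.} 174, 2011.

\bibitem[CG26]{CG} E.-K. Chrontsios-Garitsis. On the Assouad dimension of Weierstrass function graphs. arXiv:2608.11145.

\bibitem[Fal82]{Fal} K. Falconer. Hausdorff dimension and the exceptional set of projections. \emph{Mathematika} 29, 1982.

\bibitem[FH09]{FH} D.-J. Feng and H. Hu. Dimension theory of iterated function systems. \emph{Comm. Pure Appl. Math.} 62, 2009.

\bibitem[Fra20]{Fra} J. M. Fraser. \emph{Assouad Dimension and Fractal Geometry}. Cambridge University Press, 2020.

\bibitem[Fur70]{Fur} H. Furstenberg. Intersections of Cantor sets and transversality of semigroups. In \emph{Problems in Analysis}, Princeton University Press, 1970.

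\bibitem[Hoc14]{Hoc} M. Hochman. On self-similar sets with overlaps and inverse theorems for entropy. \emph{Ann. of Math.} 180, 2014.

\bibitem[Hun98]{Hunt} B. R. Hunt. The Hausdorff dimension of graphs of Weierstrass functions. \emph{Proc. Amer. Math. Soc.} 126, 1998.

\bibitem[Iuz26]{Iuz} Iuzhakov. Hausdorff dimension of Weierstrass cosine graphs for real bases. Preprint, 2026, doi:10.5281/zenodo.24395193.

\bibitem[JR21]{JR} T. Jordan and A. Rapaport. Dimension of ergodic measures projected onto self-similar sets with overlaps. \emph{Proc. Lond. Math. Soc.} 122, 2021.

\bibitem[Led92]{Led} F. Ledrappier. On the dimension of some graphs. \emph{Contemp. Math.} 135, 1992.

\bibitem[Liu26]{Liu} P. Liu. Hausdorff dimension of graphs of Weierstrass-type functions. arXiv:2612.15169.

\bibitem[LPTX26]{LPTX} J. Li, W. Pan, Y. Tong and D. Xu. Dimensions of surface repellers and attractors of non-linear planar IFSs. arXiv:2608.30744.

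\bibitem[LW77]{LW} F. Ledrappier and P. Walters. A relativised variational principle for continuous transformations. \emph{J. London Math. Soc.} 16, 1977.

\bibitem[McM84]{McM} C. McMullen. The Hausdorff dimension of general Sierpi\'nski carpets. \emph{Nagoya Math. J.} 96, 1984.

\bibitem[MW12]{MW} A. Moss and C. P. Walkden. The Hausdorff dimension of some random invariant graphs. \emph{Nonlinearity} 25, 2012.

\bibitem[Ota16]{Ota} A. Otani. Fractal dimensions of graph of Weierstrass-type function and local H\"older exponent spectra. arXiv:1603.03954.

\bibitem[Ren22]{Ren} H. Ren. A dichotomy for the dimension of SRB measure. arXiv:2208.04576.

\bibitem[RS21]{RS} H. Ren and W. Shen. A dichotomy for the Weierstrass-type functions. \emph{Invent. Math.} 226, 2021.

\bibitem[She18]{Shen} W. Shen. Hausdorff dimension of the graphs of the classical Weierstrass functions. \emph{Math. Z.} 289, 2018.

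\bibitem[Wu25]{Wu} M. Wu. Projection theorems with countably many exceptions and applications to the exact overlaps conjecture. Preprint, 2025.

\bibitem[Yu16]{Yu} H. Yu. Weak tangents and level sets of Takagi functions. arXiv:1611.04172.

\end{thebibliography}
\end{document}
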